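\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Stability of the Gleason theorem]{Stability of the Gleason theorem and of
$2$-local derivations on von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gleason theorem for signed measures is uniformly stable. On a von
Neumann algebra without type $I_2$ summand, every bounded function on projections
which is additive up to $\varepsilon$ lies within $C\varepsilon$ of a bounded linear
functional, where $C$ is an absolute constant. This contains both the Bunce--Wright
theorem and the Kalton--Roberts theorem. The main step shows that every
$C^*$-algebra is a $K$-space. We also prove that on an arbitrary von Neumann algebra
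every map which is a $2$-local derivation up to $\varepsilon$ lies within
$C\varepsilon$ of a derivation.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra, $P(M)$ its projection lattice, and
$\varepsilon\geq0$. A function $\mu:P(M)\to\mathbb C$ is called
\emph{$\varepsilon$-additive} if
$$
|\mu(p+q)-\mu(p)-\mu(q)|\leq\varepsilon
$$
whenever $pq=0$. For $\varepsilon=0$ these are the \emph{signed measures}. A map
$\Delta:M\to M$, with no linearity or continuity assumed, is called an
\emph{$\varepsilon$-$2$-local derivation} if for each pair $x,y\in M$ there is
$a\in M$ such that
$$
\|\Delta(x)-[a,x]\|\leq\varepsilon\|x\|,\qquad
\|\Delta(y)-[a,y]\|\leq\varepsilon\|y\|.
$$
All derivations of $M$ have the form $D_a=[a,\,\cdot\,]$ \cite[Theorem 4.1.6]{Sak}, so
for $\varepsilon=0$ these are the \emph{$2$-local derivations}.

The study of $2$-local derivations goes back to \v Semrl \cite{Sem}. After the cases
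of $B(H)$ \cite{Sem,AK12} and of semi-finite algebras \cite{AA}, Ayupov and
Kudaybergenov \cite{AK} showed that they are derivations on every von Neumann algebra.
This has recently been extended to $C^*$-algebras \cite{P1,P2}. The source of
linearity in \cite{AK} is the solution of the Mackey--Gleason problem: in the absence
of a type $I_2$ summand, a bounded signed measure extends to a linear functional. It is
due to Bunce and Wright \cite{BW}, following the work of Gleason \cite{Gle},
Christensen \cite{Chr} and Yeadon \cite{Yea} on positive measures.

These results require the local information to be exact. For commutative algebras it
is known that errors can be tolerated. Kalton and Roberts \cite{KR} proved that an
$\varepsilon$-additive function on a Boolean algebra is within $C\varepsilon$ of an
additive one, with $C$ independent of the algebra. They deduced that $C(\Omega)$ is a
\emph{$K$-space}. A Banach space $X$ is so called if every quasi-linear function on $X$
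is at bounded distance from a linear one on the unit ball. Equivalently, a quasi-Banach
space $Z$ is locally convex as soon as $Z/Y\cong X$ for some locally convex closed
subspace $Y$; see \cite{K78,CC}. Spaces of non-trivial type are $K$-spaces, while
$\ell_1$ is not \cite{K78}. Kalton asked whether $X$ is a $K$-space whenever $X^*$ has
finite cotype (see \cite{K03}), a condition which all $C^*$-algebras satisfy. To the
best of our knowledge the answer was unknown even for the compact operators, and no
dimension-free stability of the Gleason theorem was known even for matrix algebras.

Here we prove the Kalton--Roberts theorem for all von Neumann algebras without type
$I_2$ summand (Theorem~\ref{main}), and show on the way that every $C^*$-algebra is a
$K$-space (Theorem~\ref{kspace}). The idea of using expanding graphs comes from
\cite{KR}. The matching argument of that paper treats the points of $\Omega$ one at a
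time. We replace it by duality and a Poincar\'e inequality for functionals. The method
of obtaining such inequalities from a Mazur map is due to Matou\v sek \cite{Mat} and
Ozawa \cite{Oza}; see \cite{Ric} for the non-commutative Mazur maps.

In Section~3 we prove the corresponding uniform version of the theorem of \cite{AK}
(Theorem~\ref{der}). It needs a separate argument, because an approximating functional
is not unique, and so scalar approximations cannot be assembled into an operator. The
constant in Theorem~\ref{kspace} is explicit. Those in Theorems~\ref{main} and
\ref{der} come from a compactness argument and are not computed.

\section{Main result}

We shall use the Bunce--Wright theorem in the following form \cite[Theorem B]{BW}: if
a von Neumann algebra $M$ has no direct summand of type $I_2$, then every bounded
signed measure on $P(M)$ is the restriction of a bounded linear functional on $M$. Our
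aim is the following extension.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $M$ be a von
Neumann algebra with no direct summand of type $I_2$, and let $\mu:P(M)\to\mathbb C$ be
bounded and $\varepsilon$-additive. Then there is $\varphi\in M^*$ such that
$$
|\mu(p)-\varphi(p)|\leq C\varepsilon\qquad\text{for all } p\in P(M).
$$
If $\mu$ takes values in $[0,1]$ and $\mu(\mathbf 1)=1$, then $\varphi$ can be chosen
to be a state.
\end{thm}

Note that the estimate involves neither $M$ nor the bound of $\mu$.

A function $F:X\to\mathbb R$ on a real normed space is \emph{quasi-linear with
constant $\varepsilon$} if $F(tx)=tF(x)$ for $t\in\mathbb R$ and
$$
|F(x+y)-F(x)-F(y)|\leq\varepsilon(\|x\|+\|y\|),\qquad x,y\in X.
$$
Theorem~\ref{main} will be deduced from the next statement.

\begin{thm}\label{kspace}
Let $A$ be a $C^*$-algebra and let $F:A_{sa}\to\mathbb R$ be quasi-linear with
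constant $\varepsilon$. Then there is a linear map $\ell:A_{sa}\to\mathbb R$ such that
$$
|F(x)-\ell(x)|\leq10^7\varepsilon\|x\|,\qquad x\in A_{sa}.
$$
In particular, $A=A_{sa}\oplus iA_{sa}$ is a $K$-space.
\end{thm}

Three lemmata prepare the proof. We identify the dual of $A_{sa}$ with the space of
hermitian normal functionals on $A^{**}$, and write $\varphi=\varphi^+-\varphi^-$ for
the Jordan decomposition. The first lemma is a form of the well-known continuity of
this decomposition.

\begin{lem}\label{jordan}
For hermitian $\varphi,\psi\in A^*$ we have
$$
\|\varphi^+-\psi^+\|\leq6\,\|\varphi-\psi\|^{1/2}(\|\varphi\|+\|\psi\|)^{1/2}.
$$
\end{lem}

\begin{proof}
Put $t=\|\varphi-\psi\|$ and let $p\in A^{**}$ be the support of $\varphi^+$. Since
$\varphi(p)=\|\varphi^+\|=\sup_{0\leq x\leq\mathbf 1}\varphi(x)$, we have
$\psi(p)\geq\|\varphi^+\|-t\geq\|\psi^+\|-2t$, that is,
$$
\psi^+(\mathbf 1-p)+\psi^-(p)\leq2t.
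$$
For $\|x\|\leq1$ write
$$
\varphi^+(x)-\psi^+(x)=(\varphi-\psi)(pxp)-\psi^-(pxp)
-\psi^+((\mathbf 1-p)x)-\psi^+(px(\mathbf 1-p)).
$$
By the Cauchy--Schwarz inequality the modulus of the right side is at most
$3t+2(2t\|\psi\|)^{1/2}$. It remains to note that $t\leq\|\varphi\|+\|\psi\|$.
\end{proof}

We now recall the Margulis--Gabber--Galil expanders. For every $m$ there are four
permutations $\sigma_1,\dots,\sigma_4$ of the set $V=(\mathbb Z/m\mathbb Z)^2$ which,
together with their inverses, define an $8$-regular graph with second eigenvalue at
most $5\sqrt2$ \cite[Theorem 8.2]{HLW}. As $1-5\sqrt2/8>1/9$, any family
$(\xi_i)_{i\in V}$ in a Hilbert space satisfies
\begin{equation}\label{gap}
\mathbb E_{i,j}\|\xi_i-\xi_j\|^2\leq9\,\mathbb E_{i,k}\|\xi_i-\xi_{\sigma_k(i)}\|^2.
\end{equation}
Here and below $\mathbb E$ is the uniform average over the indicated indices
$i,j\in V$ and $k\in\{1,2,3,4\}$.

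\begin{lem}\label{poin}
If $(\varphi_i)_{i\in V}$ are hermitian functionals in $A^*$ with
$\sum_i\varphi_i=0$, then
$$
\mathbb E_i\|\varphi_i\|\leq1.5\cdot10^6\;
\mathbb E_{i,k}\|\varphi_i-\varphi_{\sigma_k(i)}\|.
$$
\end{lem}

\begin{proof}
Denote the two averages by $\alpha$ and $\beta$, respectively. Let $\xi_i$ be the
vector representing $\varphi_i^+$ in the positive cone of the standard form of
$A^{**}$. Then $\|\xi_i\|^2=\|\varphi_i^+\|$, and the Araki--Powers--St\o rmer
inequality \cite[Lemma 2.10]{Haa} reads
\begin{equation}\label{ps}
\|\xi_i-\xi_j\|^2\leq\|\varphi_i^+-\varphi_j^+\|\leq\|\xi_i-\xi_j\|\,\|\xi_i+\xi_j\|.
\end{equation}
Combining \eqref{gap}, the left half of \eqref{ps}, Lemma~\ref{jordan} and the
Cauchy--Schwarz inequality, we get
$$
\mathbb E_{i,j}\|\xi_i-\xi_j\|^2\leq54(2\alpha\beta)^{1/2}.
$$
Since $\mathbb E_{i,j}\|\xi_i+\xi_j\|^2\leq4\alpha$, the right half of \eqref{ps} gives
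$$
\mathbb E_{i,j}\|\varphi_i^+-\varphi_j^+\|\leq(216\alpha)^{1/2}(2\alpha\beta)^{1/4}.
$$
The same holds for the negative parts. Finally,
$\varphi_i=\mathbb E_j(\varphi_i-\varphi_j)$, and therefore
$$
\alpha\leq\mathbb E_{i,j}\|\varphi_i-\varphi_j\|
\leq2(216\alpha)^{1/2}(2\alpha\beta)^{1/4}.
$$
Taking fourth powers we obtain $\alpha\leq32\cdot216^2\beta\leq1.5\cdot10^6\beta$.
\end{proof}

\begin{lem}\label{flow}
Let $x_i\in A_{sa}$, $i\in V$, satisfy $\|x_i\|\leq1$ and $\sum_ix_i=0$. Then there are
$y_{i,k}\in A_{sa}$ with $\|y_{i,k}\|\leq4\cdot10^5$ such that
\begin{equation}\label{div}
x_i=\sum_{k=1}^4\bigl(y_{i,k}-y_{\sigma_k^{-1}(i),k}\bigr),\qquad i\in V.
\end{equation}
\end{lem}

\begin{proof}
Let $X_0$ be the space of families $(x_i)$ in $A_{sa}$ with zero sum, and $Y$ the space
of all families $(y_{i,k})$, both with the maximum norm. The right side of \eqref{div}
defines a bounded operator $T:Y\to X_0$. Any $\Phi\in X_0^*$ has the form
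$\Phi(x)=\sum_i\varphi_i(x_i)$ with hermitian $\varphi_i$, and after subtracting their
mean we may suppose that $\sum_i\varphi_i=0$. We have
$$
(T^*\Phi)(y)=\sum_{i,k}(\varphi_i-\varphi_{\sigma_k(i)})(y_{i,k}).
$$
Thus Lemma~\ref{poin} yields
$$
\|\Phi\|\leq\sum_i\|\varphi_i\|
\leq3.75\cdot10^5\sum_{i,k}\|\varphi_i-\varphi_{\sigma_k(i)}\|
=3.75\cdot10^5\,\|T^*\Phi\|.
$$
By the dual form of the open mapping theorem \cite[Theorem 4.13]{Rud}, the image under
$T$ of the open ball of radius $3.75\cdot10^5$ contains the open unit ball of $X_0$.
This implies the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kspace}]
Put $K=10^7\varepsilon$ and let $x_i,y_{i,k}$ be as in Lemma~\ref{flow}. Adding the
eight terms of \eqref{div} in pairs, in three rounds, we get
$$
\Bigl|F(x_i)-\sum_{k=1}^4\bigl(F(y_{i,k})-F(y_{\sigma_k^{-1}(i),k})\bigr)\Bigr|
\leq3\cdot8\cdot4\cdot10^5\,\varepsilon\leq K.
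$$
When we sum over $i$, all the values $F(y_{i,k})$ cancel. Hence
$|\sum_{i\in V}F(x_i)|\leq Km^2$. A list of length $m$, repeated $m$ times, can be
indexed by $V$. Therefore, by homogeneity, for every $m$ and $t>0$,
\begin{equation}\label{equal}
\Bigl|\sum_{i=1}^mF(x_i)\Bigr|\leq Kmt\qquad
\text{if }\ \sum_{i=1}^mx_i=0,\ \ \|x_i\|\leq t.
\end{equation}

Now let $u_1,\dots,u_r\in A_{sa}$ be non-zero elements with zero sum. Replace $u_j$ by
$n_j=\lceil\|u_j\|/t\rceil$ copies of $u_j/n_j$, apply \eqref{equal} and let $t\to0$.
This gives
\begin{equation}\label{zero}
\Bigl|\sum_jF(u_j)\Bigr|\leq K\sum_j\|u_j\|.
\end{equation}
Define
$$
\rho(x)=\inf\Bigl\{\sum_j\bigl(F(u_j)+K\|u_j\|\bigr):\ x=\sum_ju_j\Bigr\},
$$
the sums being finite. Applying \eqref{zero} to $u_1,\dots,u_r,-x$ we see that
$\rho(x)\geq F(x)-K\|x\|$. So $\rho$ is a finite sublinear function, and the
Hahn--Banach theorem provides a linear $\ell\leq\rho$. Then
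$\ell(x)\leq F(x)+K\|x\|$ for all $x$, and replacing $x$ by $-x$ gives the other half
of the required estimate.
\end{proof}

\begin{rem}
The algebra structure entered only through Lemma~\ref{poin}. Thus any Banach space
whose dual satisfies an inequality of that form, uniformly in $m$, is a $K$-space.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main}]
We may suppose that $\mu$ is real. For $\varepsilon=0$ the first assertion is the
Bunce--Wright theorem. For $\varepsilon>0$ it suffices to bound
$$
d(\mu)=\inf\Bigl\{\sup_{p\in P(M)}|\mu(p)-\varphi(p)|:\
\varphi\in M^*\text{ hermitian}\Bigr\}<\infty
$$
by an absolute multiple of $\varepsilon$. Assume that this is impossible. After scaling
and subtracting functionals, we find algebras $M_n$ without type $I_2$ summand and
$\frac1n$-additive functions $\mu_n:P(M_n)\to[-2,2]$ with $d(\mu_n)=1$. Note that
$|\mu_n(0)|\leq1/n$.

We first extend $\mu_n$ to self-adjoint elements. For each $y\in M_n$ with
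$0\leq y\leq\mathbf 1$ fix, by the spectral theorem, projections $p_k(y)$ with
$y=\sum_{k\geq1}2^{-k}p_k(y)$. If $y$ is a projection, take $p_k(y)=y$. For a
self-adjoint $x=x_+-x_-$ of norm one put
$$
F_n(x)=\sum_{k\geq1}2^{-k}\bigl(\mu_n(p_k(x_+))-\mu_n(p_k(x_-))\bigr).
$$
This function is odd, so it extends to a homogeneous function on $(M_n)_{sa}$. It
satisfies $|F_n(x)|\leq4\|x\|$, and $|F_n(p)-\mu_n(p)|\leq1/n$ for projections $p$. Let
$\varepsilon_n\leq8$ be its least quasi-linearity constant.

Fix a free ultrafilter $\omega$ on $\mathbb N$. The von Neumann algebra
$\mathcal M=\prod_nM_n$ of bounded sequences has no type $I_2$ summand, and
$(p_n)\mapsto\lim_\omega\mu_n(p_n)$ is a bounded signed measure on $P(\mathcal M)$. By
the Bunce--Wright theorem it extends to some $\Phi\in\mathcal M^*$. We claim that
\begin{equation}\label{limit}
\Phi(x)=\lim_\omega F_n(x_n),\qquad x=(x_n)\in\mathcal M_{sa}.
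\end{equation}
If $\|x_n\|=1$ for all $n$, this holds because the series above converge uniformly in
$n$. Further, for $S\notin\omega$ the functional $\Phi$ vanishes on the projections of
$\prod_{n\in S}M_n$, and hence on this whole algebra. Therefore $\Phi(y)=0$ whenever
$\lim_\omega\|y_n\|=0$. In general write $x_n=t_nx_n'$ with $t_n\geq0$ and
$\|x_n'\|=1$, and put $t=\lim_\omega t_n$. Then
$\Phi(x)=t\,\Phi((x_n'))=\lim_\omega t_nF_n(x_n')$, which is \eqref{limit}.

Choose self-adjoint $x_n,y_n$ with $\|x_n\|+\|y_n\|=1$ and
$|F_n(x_n+y_n)-F_n(x_n)-F_n(y_n)|\geq\varepsilon_n/2$. Since $\Phi$ is linear,
\eqref{limit} shows that $\lim_\omega\varepsilon_n=0$. Theorem~\ref{kspace} gives linear
maps $\ell_n$ with $|F_n(x)-\ell_n(x)|\leq10^7\varepsilon_n\|x\|$, and they are bounded
because the $F_n$ are. Hence
$$
1=d(\mu_n)\leq10^7\varepsilon_n+1/n
$$
for all $n$, a contradiction. So the first assertion holds with some constant $C_1$.

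Finally, let $0\leq\mu\leq1$ and $\mu(\mathbf 1)=1$, and take a hermitian $\varphi$
within $C_1\varepsilon$ of $\mu$. The positive part of the unit ball is the closed
convex hull of $P(M)$. Therefore $\|\varphi^-\|\leq C_1\varepsilon$ and
$|\varphi^+(\mathbf 1)-1|\leq2C_1\varepsilon$. If $2C_1\varepsilon<1$, the state
$\varphi^+/\varphi^+(\mathbf 1)$ is within $4C_1\varepsilon$ of $\mu$. Otherwise every
state is. Thus $C=4C_1$ serves for both assertions.
\end{proof}

\section{$2$-Local derivations}

For any map $\Delta:M\to M$ put $\|\Delta\|=\sup_{x\neq0}\|\Delta(x)\|/\|x\|$. For a
projection $f$ let $\Delta_f$ be the map $x\mapsto f\Delta(x)f$ on $fMf$. The left and
right supports of $x$ are denoted by $l(x)$ and $r(x)$.

\begin{thm}\label{der}
There is an absolute constant $C$ such that for every $\varepsilon$-$2$-local
derivation $\Delta$ on an arbitrary von Neumann algebra $M$ there is $a\in M$ with
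$$
\|\Delta(x)-[a,x]\|\leq C\varepsilon\|x\|\qquad\text{for all } x\in M.
$$
\end{thm}

In the lemmata below $\Delta$ is an $\varepsilon$-$2$-local derivation. Then so are
$\Delta-D_a$, $\Delta_f$ and $x\mapsto t^{-1}\Delta(tx)$ for $t>0$. An element $a$ as in
the definition will be said to \emph{serve} the pair $(x,y)$. We write $u\approx v$ if
$\|u-v\|$ is at most an absolute multiple of $\varepsilon$.

\begin{lem}\label{basic}
Let $x,y\in M$ and $p,q\in P(M)$.
\begin{enumerate}
\item[(i)] $\|\Delta(zx)-z\Delta(x)\|\leq2\varepsilon\|z\|\|x\|$ for central $z$, and
$\|\Delta(x^2)-\Delta(x)x-x\Delta(x)\|\leq3\varepsilon\|x\|^2$.
\item[(ii)] If $px=py$ and $xq=yq$, then
$\|p(\Delta(x)-\Delta(y))q\|\leq\varepsilon(\|x\|+\|y\|)$. This applies to $y=fxf$ for
any projection $f\geq p\vee q\vee r(px)\vee l(xq)$.
\item[(iii)] Let $z_j$ be orthogonal central projections with sum $\mathbf 1$, and let
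$D_j$ be derivations of $z_jM$ with $\|\Delta_{z_j}-D_j\|\leq t$. Then
$\|\Delta-D\|\leq t+2\varepsilon$ for some derivation $D$ of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) use the pairs $(x,zx)$ and $(x,x^2)$. For (ii) note that $p[a,x-y]q=0$ for all
$a$. In (iii) we have $\|z_j\Delta(x)-D_j(z_jx)\|\leq(t+2\varepsilon)\|x\|$ by (ii), so
$D(x)=\sum_jD_j(z_jx)$ is well defined and has the required properties.
\end{proof}

For the next three lemmata $M$ is non-zero, $\sigma$-finite, and of one of the types
$I_n$ $(n<\infty)$, $II_1$ or $III$. In the finite cases $\tau$ is a faithful normal
tracial state. The polar and spectral decompositions show that if $w\in gMg$ for a
projection $g$ and $\|w\|>t\geq0$, then
\begin{equation}\label{witness}
\tau(u^*w)\geq t\,\tau(u^*u)\quad\text{for some non-zero partial isometry } u\in gMg.
\end{equation}
The following proof adapts the trace identity of \cite{AK12,AA} and the use of
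invertible corners in \cite{AK}.

\begin{lem}\label{quasi}
$\|\Delta(x+y)-\Delta(x)-\Delta(y)\|\leq c\,\varepsilon(\|x\|+\|y\|)$ for all $x,y\in M$,
where $c$ is an absolute constant.
\end{lem}

\begin{proof}
By scaling it suffices to show that $w=\Delta(x+y)-\Delta(x)-\Delta(y)\approx0$ when
$\|x\|,\|y\|\leq1$.

Suppose that $M$ is finite. For $0\leq t<\|w\|$ take $u$ as in \eqref{witness}, and put
$$
p=uu^*,\quad q=u^*u,\quad f=p\vee q\vee r(px)\vee r(py)\vee l(xq)\vee l(yq).
$$
Then $\tau(f)\leq6\tau(q)$. Let $w'$ be defined as $w$, with $fxf$ and $fyf$ in place
of $x$ and $y$. Lemma~\ref{basic}(ii) gives $\|p(w-w')q\|\leq8\varepsilon$. For
$s\in fMf$ we have $\tau([a,s]u^*)+\tau(s[a,u^*])=0$, and hence
$$
|\tau(\Delta(s)u^*)+\tau(s\Delta(u^*))|\leq2\varepsilon\|s\|\tau(f).
$$
The second summand is linear in $s$, so $|\tau(w'u^*)|\leq8\varepsilon\tau(f)$.
Therefore $t\tau(q)\leq\tau(u^*w)\leq56\varepsilon\tau(q)$, and
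$\|w\|\leq56\varepsilon$.

Suppose now that $M$ is of type $III$, and write $M=M_2(\mathbb C)\otimes N$. Let
$s_1,s_2,s_3$ be the Pauli matrices. Subtracting an inner derivation, we arrange that
$\Delta(s_1)\approx\Delta(s_2)\approx0$. Since $s_3s_k+s_ks_3$ is a scalar, the pair
$(s_3,s_k)$ shows that $s_k\Delta(s_3)s_k\approx-\Delta(s_3)$ for $k=1,2,3$. The
product $s_1s_2s_3$ is a scalar too, whence $\Delta(s_3)\approx0$. Consequently
$\Delta(p)\approx0$ for each of the six projections $p=(\mathbf 1\pm s_k)/2$.

Let $p$ be one of them and let $v\in M$, $\|v\|\leq2$. The element $\hat v=pvp+3p$ has
an inverse of norm at most $1$ in $pMp$. The pair $(\hat v,p)$ gives
$(\mathbf 1-p)\Delta(\hat v)\approx\Delta(\hat v)(\mathbf 1-p)\approx0$. If $a$ serves
$(v,\hat v)$, it follows that
$(\mathbf 1-p)a\hat v\approx\hat va(\mathbf 1-p)\approx0$, and so
$(\mathbf 1-p)ap\approx pa(\mathbf 1-p)\approx0$. Thus
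\begin{equation}\label{corner}
p\Delta(v)p\approx p[a,v]p\approx p[a,\hat v]p\approx p\Delta(\hat v)p,
\end{equation}
and the last expression depends only on $pvp$.

Define a linear contraction $E_p:M\to N$ by $pvp=p\otimes E_p(v)$. For $b\in N$ with
$\|b\|\leq2$, the pair $(1\otimes b,s_k)$ shows that
$[\Delta(1\otimes b),s_k]\approx0$. Averaging over conjugations by
$\mathbf 1,s_1,s_2,s_3$ we get $\Delta(1\otimes b)\approx1\otimes T(b)$, where
$T(b)=\frac12(\mathrm{Tr}\otimes\mathrm{id})(\Delta(1\otimes b))$. Now \eqref{corner},
applied to $v$ and to $1\otimes E_p(v)$, yields
\begin{equation}\label{slice}
E_p(\Delta(v))\approx T(E_p(v)).
\end{equation}
Take $p=(\mathbf 1+s_1)/2$, $q=(\mathbf 1+s_2)/2$ and
$v=p\otimes b+(\mathbf 1-p)\otimes b'$, where $\|b\|,\|b'\|\leq1$. Since
$E_p+E_{\mathbf 1-p}=E_q+E_{\mathbf 1-q}$, from \eqref{slice} we obtain
$$
T(b)+T(b')\approx2\,T\bigl((b+b')/2\bigr)\approx T(b+b').
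$$
Using \eqref{slice} once more we get $E_p(w)\approx0$ for all six projections. They
span $M_2(\mathbb C)$, so $w\approx0$.
\end{proof}

\begin{lem}\label{bounded}
$\|\Delta\|<\infty$.
\end{lem}

\begin{proof}
By Lemma~\ref{basic}(i) it suffices to bound $\Delta$ on the unit ball. In type $I_n$
every contraction has the form $\sum z_{ij}e_{ij}$ with fixed matrix units $e_{ij}$ and
central contractions $z_{ij}$, so Lemmata~\ref{basic}(i) and \ref{quasi} apply.

In the other types, repeated halving gives orthogonal projections $f_1,f_2,\dots$ such
that $\mathbf 1$ is the sum of $2^k$ equivalent projections, one of which is $f_k$.
Some $\Delta_{f_k}$ is bounded on the unit ball. Indeed, otherwise choose contractions
$x_k\in f_kMf_k$ with $\|\Delta_{f_k}(x_k)\|>k$. Then Lemma~\ref{basic}(ii) gives
$\|\Delta(\sum_jx_j)\|\geq k-2\varepsilon$ for all $k$, which is absurd.

Let $f$ be such a projection, and let $(e_{ij})$ be a finite system of matrix units with
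$e_{11}=f$ and $\sum_ie_{ii}=\mathbf 1$. For a contraction $x\in fMf$ the pair $(x,f)$
gives $\Delta(x)\approx\Delta_f(x)+\Delta(f)x+x\Delta(f)$. So $\Delta$ is bounded on the
unit ball of $fMf$. Put $x\circ y=xy+yx$. By Lemmata~\ref{basic}(i) and \ref{quasi},
$\Delta(x\circ y)\approx\Delta(x)\circ y+x\circ\Delta(y)$ for contractions $x,y$. For
$x\in fMf$ and $i,j\neq1$ we have
$$
xe_{1j}=x\circ e_{1j},\qquad e_{i1}x=x\circ e_{i1},\qquad
e_{i1}xe_{1j}=(xe_{1j})\circ e_{i1}-\delta_{ij}x.
$$
Hence $\Delta$ is bounded on the unit ball of each $e_{ii}Me_{jj}$, and by
Lemma~\ref{quasi} on that of $M$.
\end{proof}

We need two further facts. First, every Jordan derivation of a semi-prime algebra, in
particular of a $C^*$-algebra, is a derivation \cite{Bre}. Second, a derivation
$\delta$ of a unital $C^*$-algebra $B$ with $\delta(x^*)=-\delta(x)^*$ has the form
$[h,\,\cdot\,]$, where $h\in B^{**}$ is positive and lower semi-continuous on the state
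space of $B$ \cite{OP}. The fixed point argument below is modelled on \cite{JR}.

\begin{lem}\label{step}
There is an absolute constant $\theta\in(0,1/24]$ with the following property. If
$\varepsilon\leq\theta$ and $\|\Delta\|\leq1$, then there are a non-zero central
projection $z$ and a derivation $D$ of $zM$ such that $\|\Delta_z-D\|\leq1/4$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\Delta_n$ on algebras $M_n$, with constants
$\varepsilon_n\to0$. We may suppose that the $M_n$ are all finite or all of type $III$.
Fix a free ultrafilter $\omega$, and let $B$ be the quotient of $\prod_nM_n$ by the
ideal of sequences with $\lim_\omega\|x_n\|=0$. By Lemmata~\ref{basic}(i) and
\ref{quasi}, $\delta((x_n))=(\Delta_n(x_n))$ is a well-defined linear Jordan derivation
of $B$, and so a derivation. It follows that
$$
\kappa_n=\sup_{\|x\|,\|y\|\leq1}\|\Delta_n(xy)-\Delta_n(x)y-x\Delta_n(y)\|
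$$
tends to $0$ along $\omega$.

Put $\eta=1/40$. For $\omega$-almost all $n$ we shall find a contraction $b_n$, a
non-zero central projection $z_n$ and a projection $g_n\leq z_n$ such that, with
$b=(b_n)$ and $g=(g_n)$,
\begin{equation}\label{goal}
z_n-g_n\preceq g_n,\qquad\|(\delta-D_b)_g\|\leq2\eta.
\end{equation}

\emph{Finite case.} Consider the set $S$ of elements $\Delta_n(u)u^*$, where $u$ is
unitary. Let $b_n$ and $R\leq1$ be the centre and the radius of the smallest closed
ball of $L^2(M_n,\tau)$ containing $S$. The centre lies in the closed convex hull of
$S$, so it is a contraction in $M_n$. The isometry
$T_u\xi=u\xi u^*+\Delta_n(u)u^*$ takes $\Delta_n(v)v^*$ to within $\kappa_n$ of
$\Delta_n(uv)(uv)^*$. Hence $S$ also lies in the ball of radius $R+\kappa_n$ about
$T_ub_n$. The parallelogram law and the minimality of $R$ give
$$
\|\Delta_n(u)-[b_n,u]\|_2^2=\|T_ub_n-b_n\|_2^2\leq2\bigl((R+\kappa_n)^2-R^2\bigr).
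$$
Put $\Gamma_n=\Delta_n-D_{b_n}$. Every contraction is half of a sum of four unitaries,
so $\beta_n=\sup_{\|x\|\leq1}\|\Gamma_n(x)\|_2$ tends to $0$ along $\omega$.

Call a triple $(f,x,u)$ \emph{bad} if $f\in P(M_n)$, $x\in fM_nf$ is a contraction,
$u\in fM_nf$ is a non-zero partial isometry, and
$$
\tau(f)\leq4\tau(u^*u),\qquad\operatorname{Re}\tau(u^*\Gamma_n(x))\geq\eta\,\tau(u^*u).
$$
Take a maximal family of bad triples $(f_i,x_i,u_i)$ with orthogonal $f_i$, and put
$x=\sum_ix_i$, $u=\sum_iu_i$ and $e=\mathbf 1-\sum_if_i$. If $2\varepsilon_n<\eta$,
then Lemma~\ref{basic}(ii) with $p=q=f_i$ gives
$$
\beta_n\geq\operatorname{Re}\tau(u^*\Gamma_n(x))
\geq\tfrac14(\eta-2\varepsilon_n)\,\tau(\mathbf 1-e).
$$
So $\tau(e)>1/2$ for $\omega$-almost all $n$.

We claim that $\|e\Gamma_n(y)e\|\leq\eta+2\varepsilon_n$ for every contraction
$y\in eM_ne$. If not, apply \eqref{witness} to $e\Gamma_n(y)e$ with
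$t=\eta+2\varepsilon_n$, obtaining a partial isometry $v\in eM_ne$. Put $p=vv^*$,
$q=v^*v$ and $f=p\vee q\vee r(py)\vee l(yq)\leq e$. By Lemma~\ref{basic}(ii) the triple
$(f,fyf,v)$ is bad, contrary to maximality.

By the comparison theorem there is a central projection $z_n$ with
$z_n(\mathbf 1-e)\preceq z_ne$ and
$(\mathbf 1-z_n)e\preceq(\mathbf 1-z_n)(\mathbf 1-e)$. It is non-zero when
$\tau(e)>1/2$, and \eqref{goal} holds with $g_n=z_ne$.

\emph{Type $III$ case.} Take $b_n=0$ and write $\delta=\delta_1+i\delta_2$, where the
derivations $\delta_j$ satisfy $\delta_j(x^*)=-\delta_j(x)^*$. Let $h$ be a positive
lower semi-continuous element implementing $\delta_1$. A lower semi-continuous affine
function on a compact convex set is the supremum of its continuous affine minorants. So
there is a self-adjoint $k=(k_n)\in B$ with $k\leq h$ whose spectrum meets
$(\|h\|-\eta,\infty)$. Let $e_n$ be the spectral projection of $k_n=k_n^*$ for this
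interval. Then $e=(e_n)\neq0$ and
$$
(\|h\|-\eta)e\leq ehe\leq\|h\|e,
$$
whence $\|(\delta_1)_e\|\leq\eta$. Repeating the argument for the derivation
$(\delta_2)_e$ of $eBe$, we get a non-zero projection $g=(g_n)\leq e$ with
$\|\delta_g\|\leq2\eta$. Let $z_n$ be the central support of $g_n$. In a
$\sigma$-finite algebra of type $III$ we have $g_n\sim z_n$, so \eqref{goal} holds.

\emph{Conclusion.} Put $z=(z_n)$ and $\delta'=\delta-D_b$. By \eqref{goal} there are
partial isometries $v_1=g$ and $v_2$ in $gB$ with $v_1^*v_1+v_2^*v_2=z$. Since $z$ is a
central projection, $\delta'(z)=0$, and we may set
$$
a=\sum_j\delta'(v_j^*)v_j=-\sum_jv_j^*\delta'(v_j).
$$
For $x\in zB$ the Leibniz rule gives
$$
\delta'(x)-[a,x]=\sum_{i,j=1}^2v_i^*\,\delta'_g(v_ixv_j^*)\,v_j,
$$
and the right side has norm at most $8\eta\|x\|=\|x\|/5$. Lift $z(a+b)$ to a bounded
sequence $a_n\in z_nM_n$. Then
$\lim_\omega\|(\Delta_n)_{z_n}-D_{a_n}\|\leq1/5$, which contradicts the choice of the
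$\Delta_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{der}]
A uniform limit of derivations is a derivation, so we may suppose that $\varepsilon>0$.

First let $M$ be as in the last three lemmata. The distance $d$ from $\Delta$ to the
derivations is finite by Lemma~\ref{bounded}. Assume that $2d\theta\geq\varepsilon$, and
choose a derivation $D$ with $\|\Delta-D\|\leq2d$. Lemma~\ref{step} applies to
$\Gamma=(\Delta-D)/(2d)$ on every non-zero central summand of $M$. A maximality argument
and Lemma~\ref{basic}(iii) then show that $\Gamma$ is within $1/4+2\theta\leq1/3$ of a
derivation. So $d\leq2d/3$, which is impossible. Hence $d<\varepsilon/(2\theta)$.

Now let $M$ be arbitrary. Denote by $\mathcal F$ the set of $\sigma$-finite projections
whose component in the semi-finite summand of $M$ is finite. This set is closed under
finite suprema and subequivalence, and its supremum is $\mathbf 1$. For
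$f\in\mathcal F$ the algebra $fMf$ is a direct sum of algebras of the kind just
considered. By Lemma~\ref{basic}(iii) there is $a_f\in fMf$ with
$\|\Delta_f-D_{a_f}\|\leq(1/(2\theta)+2)\varepsilon$. Put $C=1/(2\theta)+4$. For
$x\in M$ and $p,f\in\mathcal F$ with $f\geq p\vee r(px)\vee l(xp)$,
Lemma~\ref{basic}(ii) gives
\begin{equation}\label{last}
\|p(\Delta(x)-[a_f,x])p\|\leq C\varepsilon\|x\|.
\end{equation}

Fix an ultrafilter on $\mathcal F$ containing all its tails. By \eqref{last} the
weak$^*$ limits $\lim_fp[a_f,x]p$ exist and are bounded uniformly in $p$. They are also
compatible under compression. So there is a unique $D(x)\in M$ with
$$
pD(x)p=\lim_fp[a_f,x]p,\qquad p\in\mathcal F.
$$
The map $D$ is linear, and $\|\Delta-D\|\leq C\varepsilon$ by \eqref{last}. For
$x,y\in M$ and $q=p\vee r(px)\vee l(yp)\in\mathcal F$ we have
$$
p[a_f,xy]p=p\bigl(q[a_f,x]q\bigr)yp+px\bigl(q[a_f,y]q\bigr)p.
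$$
Passing to the limit in $f$ and then letting $p$ increase to $\mathbf 1$, we obtain the
Leibniz rule for $D$. Thus $D=D_a$ for some $a\in M$, as required.
\end{proof}

\end{document}
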